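\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\RR{\mathbb R}\def\EE{\mathbb E}\def\PP{\mathbb P}
\def\HH{\mathcal H}\def\cD{\mathcal D}\def\cN{\mathcal N}
\def\si{\sigma}\def\la{\lambda}\def\al{\alpha}\def\ga{\gamma}
\def\th{\theta}\def\ep{\varepsilon}\def\La{\Lambda}\def\om{\omega}

\begin{document}

\title[Localization of fractional It\^o equations]{It\^o equations driven by fractional Brownian motion localize at the minimum of the diffusion coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the large time behavior of $dX_t=b(X_t)dt+\si(X_t)dB_t$, where $B$ is a fractional Brownian motion with $H>1/2$, $dB$ is the It\^o (Wick, divergence) differential, and $b$ and $\si>0$ are periodic. The solution, defined for all times by vanishing viscosity, does not average its coefficients. It selects their values at the minimum point $x_*$ of $\si$. For every drift, $X_t/t$ converges to $b(x_*)$ and has the same large deviations as $b(x_*)+\si(x_*)B_t/t$. The homogenized equation is $dX_t=b(x_*)dt+\si(x_*)dB_t$. Without drift, and for a nondegenerate minimum, the mean distance from $X_t$ to $x_*+\mathbb Z$, averaged over $[T,2T]$, has the exact order $T^{-H(2H-1)/(1+H)}$. With several noises and no drift, the effective coefficient is the point of least norm in the convex hull of the range of $\si$.
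\end{abstract}
\maketitle

\section{Introduction}

Fix $H\in(1/2,1)$. Let $\Omega$ be the space of continuous paths from $[0,\infty)$ to $\RR^m$ starting at $0$. Under $\PP$, let the coordinate process $B=(B^1,\dots,B^m)$ consist of independent fractional Brownian motions, so that
\[
\EE(B^j_tB^j_s)=\tfrac12\big(t^{2H}+s^{2H}-|t-s|^{2H}\big).
\]
We consider the scalar equation
\begin{equation}\label{sde}
X_t=x+\int_0^tb(X_s)\,ds+\int_0^t\si(X_s)\cdot dB_s ,
\end{equation}
with the It\^o type (divergence) integral of \cite{DHP}. Unlike the pathwise integral, it has mean zero. This is the reason for using it in models: one would like to read $b$ as the trend and $\si\,dB$ as a centered perturbation of it.

When $\si$ is linear in $x$, the equation can be solved by an anticipating Girsanov transformation. This method is due to Buckdahn \cite{Bu} and was adapted to fractional noise by Jien and Ma \cite{JM}. For nonlinear $\si$, Hu \cite{Hu} observed that \eqref{sde} is a first order hyperbolic equation on $\Omega$, formally
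\begin{equation}\label{hyp}
\partial_tX+D^\phi_t[\si(X)]=b(X)+\si(X)\dot B_t\qquad(m=1),
\end{equation}
where $D_t^\phi$ is the Malliavin derivative \eqref{Dphi}. He solved it by characteristics up to a small random time. This leaves the modeling question open. Does the nonlinear equation behave, over long times, like a perturbation of its drift?

Periodic coefficients are the basic test. Suppose that $m=1$, $b=0$, and $\si>0$ has period one. For Brownian motion, $X$ modulo $1$ has an invariant density proportional to $\si^{-2}$, and the effective diffusion coefficient is $(\int_0^1\si^{-2})^{-1/2}$; see \cite{BLP}. For the pathwise fractional equation, the effective coefficient is $(\int_0^1\si^{-1})^{-1}$, as its explicit solution shows. Averaging and homogenization with fractional noise have been studied for pathwise equations in \cite{HL,GL}. We know of no corresponding result for \eqref{sde} with nonlinear $\si$.

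We show that \eqref{sde} behaves quite differently. Here is a heuristic explanation. Since $D_t^\phi B_t=Ht^{2H-1}\to\infty$, the transport term in \eqref{hyp} eventually dominates and forces $\si(X)$ to be almost constant. But $X$ is an increasing function of the noise and must pass through many periods, so it does this by shocks. By Oleinik's condition \cite{Ol}, an upward shock is admissible only if the graph of the flux $\si$ lies above its chord. The constant must therefore be $\min\si$.

The characteristic solution cannot be used once shocks form. In Section 4 we define $X$ for all times by vanishing viscosity, and we show that it solves \eqref{sde} and continues every smooth local solution. All statements below concern this solution. We do not claim that the identity \eqref{sde} alone determines it. In (i)--(iii), $m=1$ and $\si>0$ has a unique minimum point $x_*$ modulo $1$.

\begin{enumerate}
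\item[(i)] For every periodic drift, $X_T/T\to b(x_*)$. Moreover, $X_T/T$ satisfies the large deviation principle with speed $T^{2-2H}$ and rate function $(y-b(x_*))^2/(2\si(x_*)^2)$ (Theorem \ref{ldp}). So an arbitrarily small centered noise can turn a bounded motion into a motion of unit speed (Example \ref{ex}).

\item[(ii)] The solution with coefficients $b(\cdot/\ep)$, $\si(\cdot/\ep)$ converges to $x+b(x_*)t+\si(x_*)B_t$, and the occupation measure of its fast variable converges to the Dirac mass at $x_*$ (Theorem \ref{hom}). If $H>25/26$ and the minimum is nondegenerate, the same collapse occurs as $T\to\infty$ for any fixed drift, even if $x_*$ is a repelling equilibrium (Theorem \ref{fixed}).

\item[(iii)] If $b=0$ and $\si''(x_*)>0$, then for $k=1,2$,
\[
\frac1T\int_T^{2T}\EE\,\mathrm{dist}(X_t,x_*+\mathbb Z)^k\,dt\asymp T^{-k\ga},
\qquad \ga:=\frac{H(2H-1)}{1+H}
\]
(Theorem \ref{sharp}).

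\item[(iv)] If $b=0$ and $m$ is arbitrary, then $\|X_T-x-\bar\si\cdot B_T\|_2\le CT^{H-\ga}$, where $\bar\si$ is the point of least norm in the convex hull of $\si(\RR)$ (Theorem \ref{nodrift}).
\end{enumerate}
Statements (i), (iii), (iv) and the first part of (ii) hold for all $H\in(1/2,1)$. We have not proved the second part of (ii) for $H\le25/26$.

The construction in Section 4 adapts the doubling of variables of Kruzhkov and Kuznetsov \cite{Kr,Ku} and uses the test functions of Yamada and Watanabe \cite{YW}. The main argument is in Sections 5 and 6. We apply It\^o's formula to convex functions whose curvature is concentrated near the minima of $\si$, in the spirit of perturbed test functions \cite{Ev}. With a drift, this must be done under an exponential tilt, where the usual bounds on the Malliavin derivative are useless. Lemma \ref{key} replaces them. It rests on the positive correlation between the past and the increments of $X$, as for the demimartingales of \cite{NW}. Sections 2 and 3 contain the notation and the It\^o formula that we need.

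\section{Preliminary}

We work on an interval $[0,T_0]$, where $T_0$ is larger than every time that occurs. Put
\[
\phi(u,v)=H(2H-1)|u-v|^{2H-2},\qquad a_t=\int_0^t\phi(t,u)\,du=Ht^{2H-1}.
\]
Let $\HH$ be the completion of the $\RR^m$-valued step functions for the product $\langle f,g\rangle=\iint f(u)\cdot g(v)\phi(u,v)\,du\,dv$. We write $D$ for the Malliavin derivative, $\delta$ for the divergence, $\cN=\delta D$, and $P_s=e^{-s\cN}$. The integral in \eqref{sde} is $\delta(\si(X)1_{[0,t]})$. We use the following facts, with $p\ge2$ (see \cite[Chapters 1 and 5]{Nu}):
\begin{equation}\label{meyer}
\begin{gathered}
\|f\|_\HH\le C\|f\|_{L^{1/H}},\qquad \|\delta(v)\|_p\le C_p\|v\|_{\mathbb D^{1,p}(\HH)},\\
\|P_sF\|_{1,p}\le C(1+s^{-1/2})\|F\|_p,
\end{gathered}
\end{equation}
together with $DP_s=e^{-s}P_sD$, $P_s\delta=e^{-s}\delta P_s$ and $D_u\delta(v)=v_u+\delta(D_uv)$.

Let $\cD_p$ be the reflexive space of those $F\in\mathbb D^{1,p}$ whose derivative is a process in $L^p(\Omega\times[0,T_0])$. Its norm is $\|F\|_p+\|DF\|_{L^p(\Omega\times[0,T_0])}$. Let $\cD=\bigcap_p\cD_p$, and set
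\begin{equation}\label{Dphi}
D^\phi_tF=\int_0^{T_0}\phi(t,u)D_uF\,du,\qquad D_gF=\int_0^{T_0}g(u)\cdot D_uF\,du .
\end{equation}
For large $p$, the map $(t,F)\mapsto D_t^\phi F$ is continuous from $[0,T_0]\times\cD_p$ to $L^p$.

A bounded function $g$ is called \emph{admissible} if there is $h\in\HH$ with $\langle h,f\rangle=\int g\cdot f$ for all $f\in L^2$. We then write $\hat g=\delta(h)$. In this case $\EE[D_gF]=\EE[F\hat g]$, and the Cameron--Martin formula holds for the shift of $\om$ by $\int_0^\cdot g$. Since $\|f\|^2_\HH=c_H\int|\mathcal Ff(\xi)|^2|\xi|^{1-2H}d\xi$, where $\mathcal F$ is the Fourier transform, the Cauchy--Schwarz inequality shows that indicators of intervals are admissible, with
\begin{equation}\label{ind}
\EE\,\hat g^2\le C(t-r)^{2-2H}\quad\text{for }g=1_{[r,t]} .
\end{equation}
Hence $C^1$ functions are admissible too. We shall also use
\[
g_{t,\tau}(u)=\frac1\tau\int_t^{t+\tau}\phi(v,u)\,dv,\qquad \hat g_{t,\tau}=\frac{B_{t+\tau}-B_t}{\tau}.
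\]
For $0\le u<t$ and $0\le r<t$ we have
\begin{gather}
0\le\phi(t,u)-g_{t,\tau}(u)\le\min\Big(1,\frac\tau{t-u}\Big)\phi(t,u),\label{k1}\\
\int_r^t\phi(v,u)\,dv\le C(t-r)\phi(t,u).\label{k2}
\end{gather}
The first follows from $(1+y)^{2H-2}\ge1-y$. For the second, treat the cases $t-u\ge2(t-r)$ and $t-u<2(t-r)$ separately. The constants in \eqref{ind} and \eqref{k2} depend only on $H$.

\section{An It\^o formula in the mean}

Let $\nu\ge0$. We call a process $U$ \emph{regular}, and write
\[
dU=A\,dt+\Sigma\cdot dB-\nu\cN U\,dt,
\]
if $U$ is continuous in every $\cD_p$, the processes $A$ and $\Sigma$ are continuous in $L^2$, and
\begin{equation}\label{weak}
\EE[F(U_t-U_s)]=\int_s^t\EE\big[FA_r+\Sigma_r\cdot D^\phi_rF-\nu\langle DF,DU_r\rangle\big]dr,\qquad F\in\cD .
\end{equation}
The processes $t$ and $B^j_t$, and any time-independent element of $\cD$, are regular with $\nu=0$.

\begin{lemma}\label{ito}
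Let $U=(U^1,\dots,U^k)$ have regular components, with data $A^i,\Sigma^i,\nu_i$. Let $\Phi\in C^2(\RR^k)$ have derivatives of polynomial growth. Exponential growth is allowed if $\sup_t\EE e^{c|U_t|}<\infty$ for all $c$. Then
\[
\frac d{dt}\EE\Phi(U_t)=\sum_i\EE[\partial_i\Phi\,A^i]
+\sum_{i,j}\EE\big[\partial_{ij}\Phi\,\big(\Sigma^i\cdot D_t^\phi U_t^j-\nu_i\langle DU^i_t,DU^j_t\rangle\big)\big].
\]
\end{lemma}

\begin{proof}
Write $\Phi(U_t)-\Phi(U_s)=\sum_iF^i_{s,t}(U^i_t-U^i_s)$, where
\[
F^i_{s,t}=\int_0^1\partial_i\Phi\big(U_s+y(U_t-U_s)\big)\,dy .
\]
By the chain rule and H\"older's inequality, $(s,t)\mapsto F^i_{s,t}$ is continuous in every $\cD_p$. Apply \eqref{weak} to $U^i$ with $F=F^i_{s,t}$, divide by $t-s$, and let $t-s\to0$.
\end{proof}

Following \cite{YW}, fix convex functions $\eta_n\in C^2(\RR)$ that vanish on $(-\infty,0]$, have $\eta_n''$ bounded, and satisfy
\[
0\le\eta_n'\le1,\qquad z^+-1/n\le\eta_n(z)\le z^+,\qquad |z|\eta_n''(z)\le1/n .
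\]

\begin{lemma}\label{comp}
Let $b,\si$ be Lipschitz, and let $L$ be the Lipschitz constant of $b$. Let $U,V$ be regular, with the same $\nu$ and the same initial value. Suppose that their data $(A,\Sigma)$ are $(b(U)+R,\si(U))$ and $(b(V),\si(V))$. Then
\[
\EE(U_t-V_t)^\pm\le e^{Lt}\int_0^t\EE R_s^\pm\,ds .
\]
\end{lemma}

\begin{proof}
Put $Z=U-V$. The viscous term in Lemma \ref{ito} is nonpositive, so
\[
\frac d{dt}\EE\eta_n(\pm Z_t)\le L\,\EE Z_t^\pm+\EE R_t^\pm+\frac Cn\EE|D_t^\phi Z_t| .
\]
Integrate, let $n\to\infty$, and use Gr\"onwall's lemma.
\end{proof}

\section{The global solution}

In this section $b\in C_b^1(\RR)$, $\si\in C_b^1(\RR;\RR^m)$ and $L=\|b'\|_\infty$. Periodicity is not needed, and constants may depend on $T_0$.

\subsection{The viscous equation}
For $0<\nu\le1$ we add the term $-\nu\cN X\,dt$ to \eqref{sde}. The mild form of the new equation is
\begin{equation}\label{mild}
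X_t^\nu=x+\int_0^tP_{\nu(t-s)}b(X_s^\nu)\,ds+I_t(\si(X^\nu)),
\end{equation}
where $I_t(v)=\delta\big(s\mapsto1_{[0,t]}(s)e^{-\nu(t-s)}P_{\nu(t-s)}v_s\big)$.

\begin{lemma}\label{visc}
Equation \eqref{mild} has a unique solution. It is adapted and regular, with $A=b(X^\nu)$ and $\Sigma=\si(X^\nu)$. The same holds for the drift $b+g(t)\cdot\si$ when $g$ is continuous.
\end{lemma}

\begin{proof}
Let $p>2/(2H-1)$. By \eqref{meyer} and the inequalities of Minkowski and H\"older,
\[
\|I_t(v)\|_p\le C_\nu\Big(\int_0^t(t-s)^{-\frac1{2H}}\|v_s\|_p^{1/H}ds\Big)^H
\le C_\nu\Big(\int_0^t\|v_s\|_p^p\,ds\Big)^{1/p}.
\]
The integrand of $I_t(v)$ is continuous in $t$ with values in $L^{1/H}([0,T_0];\mathbb D^{1,p})$, by uniform integrability. So $I_t(v)$ is continuous in $L^p$. Because
\begin{equation}\label{DI}
D_uI_t(v)=1_{\{u\le t\}}e^{-\nu(t-u)}P_{\nu(t-u)}v_u+I_t\big(e^{-\nu(t-\cdot)}D_uv\big),
\end{equation}
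the estimate and the continuity also hold with $\cD_p$ in place of $L^p$.

Hence the Picard iterates $Y^k$ converge in $C([0,T_0];L^p)$ to the unique solution. They are adapted, and
\[
\|Y^{k+1}_t\|^p_{\cD_p}\le C_\nu+C_\nu\int_0^t\|Y^k_s\|^p_{\cD_p}ds .
\]
The limit is therefore bounded in $\cD_p$, and then continuous in $\cD_p$ by \eqref{mild}. If $F$ belongs to $\cD$ and to the $k$th chaos, \eqref{mild} gives
\[
\EE[FX^\nu_t]=x\EE F+\int_0^te^{-\nu k(t-s)}\EE\big[Fb(X^\nu_s)+\si(X^\nu_s)\cdot D_s^\phi F\big]ds .
\]
This implies \eqref{weak} for such $F$. Chaos expansion in $\cD_2$ gives it for all $F\in\cD$, since $\int_s^t\|D^\phi_rF\|_2\,dr\le C\|F\|_{\cD_2}$.
\end{proof}

\begin{lemma}\label{bounds}
The following hold uniformly in $\nu\in(0,1]$.
\begin{enumerate}
\item[(i)] $\EE|D_uX^\nu_t|\le2m\|\si\|_\infty e^{Lt}$ for almost every $u\le t$, and $D_uX_t^\nu=0$ for $u>t$.
\item[(ii)] $\EE(X_t^\nu)^2+\nu\int_0^t\EE\|DX^\nu_s\|_\HH^2\,ds\le C$.
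\item[(iii)] If $m=1$ and $\inf\si>0$, then $D_uX^\nu_t\ge0$, and $\sup_{t,\nu}\EE e^{c|X_t^\nu|}<\infty$ for all $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $f\in\HH$ put $\mathsf SF(f)=\EE[F\exp(\delta(f)-\|f\|_\HH^2/2)]$, and let $\phi f$ be the function such that $\langle f,k\rangle=\int\phi f\cdot k$. With $f_r=e^{-\nu r}f$, equation \eqref{mild} is equivalent to
\[
\mathsf SX^\nu_t(f)=x+\int_0^t\big[\mathsf Sb(X_s^\nu)(f_{t-s})+\mathsf S\si(X_s^\nu)(f_{t-s})\cdot\phi f_{t-s}(s)\big]ds .
\]
Let $g\in C^1$, and write $g=\phi h$ with $h\in\HH$. Shifting $\om$ by $\int_0^\cdot g$ replaces $\mathsf SF(f)$ by $\mathsf SF(f+h)$. Also $(f+\ep e^{\nu t}h)_{t-s}=f_{t-s}+\ep e^{\nu s}h$. It follows that $X_t^\nu(\om+\ep e^{\nu t}\int_0^\cdot g)$ solves \eqref{mild} with the drift $b+\ep e^{\nu s}g(s)\cdot\si$. Apply Lemma \ref{comp}, divide by $\ep$ and let $\ep\downarrow0$:
\[
\EE(D_gX_t^\nu)^\pm\le e^{Lt}\int_0^t\sup_y\,(g(s)\cdot\si(y))^\pm\,ds .
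\]
This extends to all $g\in L^2$. Lebesgue's differentiation theorem now gives (i) and the first part of (iii). Part (ii) follows from (i) and Lemma \ref{ito} with $\Phi(y)=y^2$.

For the rest of (iii), let $G_t=\int_0^te^{-\nu(t-s)}dB_s$, and let $\Psi'=\si(\Psi)$, $\Psi(0)=x$. Apply Lemma \ref{ito} to $F\,\Psi(G_t\pm ct)$ with $F\in\cD$. It shows that $U^\pm_t=\Psi(G_t\pm ct)$ is regular, with $\Sigma=\si(U^\pm)$ and
\[
A=\si(U^\pm)\big[\pm c+\si'(U^\pm)\big(D^\phi_tG_t-\nu\|DG_t\|^2_\HH\big)\big].
\]
For a large $c$ independent of $\nu$, Lemma \ref{comp} gives $U^-\le X^\nu\le U^+$. Thus $|X^\nu_t-x|\le\|\si\|_\infty(|G_t|+ct)$.
\end{proof}

\subsection{Vanishing viscosity}

\begin{theorem}\label{exist}
As $\nu\to0$, $X^\nu$ converges in $C([0,T_0];L^1)$ to an adapted process $X$. For every $t$, $\si(X)1_{[0,t]}$ belongs to the domain of $\delta$ and \eqref{sde} holds.
\end{theorem}

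\begin{proof}
Let $\tilde B$ be an independent copy of $B$, and let $\rho\in[0,1]$. Write $U=X^\nu$. Let $Y$ and $\nabla Y$ denote $X^\mu$ and $DX^\mu$ evaluated at $\rho B+\sqrt{1-\rho^2}\tilde B$. For the $2m$-dimensional noise $(B,\tilde B)$, both $U$ and $Y$ are regular. Their coefficients $\Sigma$ are $(\si(U),0)$ and $(\rho\si(Y),\sqrt{1-\rho^2}\si(Y))$.

Put $u(t,\rho)=\EE\eta_n(U_t-Y_t)$. Gaussian interpolation, applied first to smooth cylindrical variables and then extended by density, gives
\[
\partial_\rho u=-\EE[\eta_n''\langle DU,\nabla Y\rangle].
\]
Lemma \ref{ito} gives
\begin{align*}
\partial_tu={}&\EE[\eta_n'\,(b(U)-b(Y))]\\
&+\EE\big[\eta_n''\big\{(\si(U)-\rho\si(Y))\cdot D_t^\phi U+(\si(Y)-\rho\si(U))\cdot\nabla^\phi_tY\big\}\big]\\
&-\EE\big[\eta_n''\big\{\nu\|DU\|_\HH^2+\mu\|\nabla Y\|_\HH^2-(\nu+\mu)\rho\langle DU,\nabla Y\rangle\big\}\big].
\end{align*}
Both partial derivatives are continuous. Fix $t_1$ and take $\rho(t)=e^{-(\nu+\mu)(t_1-t)}$. The terms containing $\langle DU,\nabla Y\rangle$ then cancel, and Lemma \ref{bounds}(i) yields
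\[
\frac d{dt}u(t,\rho(t))\le Lu+C/n+C(\nu+\mu)\|\eta_n''\|_\infty .
\]
Since $\rho(t_1)=1$, we get $\EE(X^\nu_{t_1}-X^\mu_{t_1})^+\le C/n+C(\nu+\mu)\|\eta_n''\|_\infty$. By symmetry, $X^\nu$ is Cauchy.

By Lemma \ref{bounds}(ii), $X_t\in L^2$ and the viscous term in \eqref{weak} is $O(\sqrt\nu)$. Therefore
\[
\EE\Big[F\Big(X_t-x-\int_0^tb(X_s)ds\Big)\Big]=\EE\langle DF,\si(X)1_{[0,t]}\rangle,\qquad F\in\cD,
\]
which is the assertion.
\end{proof}

From now on, \emph{the solution} of \eqref{sde} means this process $X$. It does not depend on $T_0$. The next result, which is not used later, says that $X$ continues every smooth solution defined for small noise and small time. One may take for $N$ the $q$-variation norm of $B$ on $[0,T_0]$, with $q>1/H$.

\begin{proposition}
Let $N\in\cD$ satisfy $|D_uN|\le1$, and let $R\in\RR$. Let $U$ be continuous in every $\cD_p$, with $U_0=x$. Suppose that \eqref{weak} holds with $A=b(U)$, $\Sigma=\si(U)$ and $\nu=0$, for all $F\in\cD$ that vanish on $\{N\ge R\}$. Then $U_t=X_t$ almost surely on $\{N+ct<R\}$, where $c=2\|\si'\|_\infty a_{T_0}$.
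\end{proposition}

\begin{proof}
Let $\psi\in C_b^2$ be nonincreasing, positive on $(-\infty,R)$, and zero on $[R,\infty)$. Put $Z=\pm(U-X^\nu)$ and $u(t)=\EE[\psi(N+ct)\eta_n(Z_t)]$. The proof of Lemma \ref{ito} applies, because the variable against which $U$ is tested vanishes on $\{N\ge R\}$.

We have $\psi'\le0$ and $|\eta_n'(Z)(\si(U)-\si(X^\nu))\cdot D_t^\phi N|\le cZ^+$. So the nonviscous terms containing $\psi'$ sum to at most $C/n$, and
\[
u'\le Lu+C/n+C_n\nu\,\EE\big[\|DX^\nu\|_\HH(\|DU\|_\HH+\|DN\|_\HH)\big].
\]
Integrate. Let $\nu\to0$ using Lemma \ref{bounds}(ii), and then let $n\to\infty$.
\end{proof}

\section{Equations without drift}

In this section $b=0$, and $\si\in C^2(\RR;\RR^m)$ has period one. From now on constants depend only on $H$ and $\si$, unless we say otherwise. In particular they do not depend on $x$, $\nu$ or $T_0$. Translating the coefficients, we take $x=0$ in the proofs. Recall that $\ga=H(2H-1)/(1+H)$.

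\begin{lemma}\label{osc}
Let $f\in C_b^1(\RR)$, let $F\in\cD$ satisfy $|F|\le1$, and let $g=g_{t,\tau}e_j$, where $e_j$ is a coordinate vector. Then
\[
\big|\EE[Ff'(X^\nu_t)\,e_j\cdot D_t^\phi X_t^\nu]\big|
\le\|f(X_t^\nu)\|_2\,\|F\hat g-D_gF\|_2+C\|f'\|_\infty\tau^{2H-1}.
\]
In particular, let $k$ be continuous and periodic with mean zero, $\int_0^1|k|\le1$ and $|k|\le1/w$. Then
\begin{equation}\label{osc2}
\big|\EE[k(X_t^\nu)D^\phi_tX_t^\nu]\big|\le Cw^{1-1/H}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{k1}, $\int_0^t|\phi(t,u)-g_{t,\tau}(u)|\,du\le C\tau^{2H-1}$. By Lemma \ref{bounds}(i), replacing $e_j\cdot D^\phi_t$ by $D_g$ therefore costs at most $C\|f'\|_\infty\tau^{2H-1}$. Next,
\[
\EE[FD_gf(X_t^\nu)]=\EE[f(X_t^\nu)(F\hat g-D_gF)].
\]
For \eqref{osc2}, take $F=1$, $f=\int_0^\cdot k$ and $\tau=w^{1/H}$, and use $\|\hat g\|_2=\tau^{H-1}$.
\end{proof}

\begin{theorem}\label{nodrift}
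Let $\bar\si$ be the point of least norm in the convex hull of $\si(\RR)$. Then for $T\ge1$,
\[
\EE(X_T-x-\bar\si\cdot B_T)^2+\int_0^Ta_t\,\EE\big[\bar\si\cdot(\si(X_t)-\bar\si)\big]dt\le CT^{2H-2\ga}.
\]
The integrand is nonnegative. If $m=1$ and $\si>0$, then $\bar\si=\min\si$.
\end{theorem}

\begin{proof}
Nonnegativity is the usual property of the projection onto a convex set. Write $\bar\si=\int\si\,d\mu$, where $\mu$ is a probability measure on the circle. Put $w=T^{-\ga}$, so that
\[
w^2T^{2H}=Tw^{1-1/H}=T^{2H-2\ga}\ge1 .
\]
Let $\th_0$ be a smooth even probability density, positive exactly on $(-\frac12,\frac12)$. Let $\th$ be the periodic function $\mu*w^{-1}\th_0(\cdot/w)$. Then $0\le\th\le C/w$ and $\int_0^1\th=1$. Since $\th_0$ is even and $\si\in C^2$, the vector $c=\int_0^1\th\si$ satisfies $|c-\bar\si|\le Cw^2$.

Choose $\eta$ with $\eta''=\th$ and $|\eta(y)-y^2/2|\le1$. By Lemma \ref{ito},
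\[
\EE\eta(X_T^\nu)+E_\nu=\eta(0)+\int_0^T\EE[(\th\si)(X_t^\nu)\cdot D_t^\phi X^\nu_t]\,dt,
\]
where $E_\nu=\nu\int_0^T\EE[\th(X_t^\nu)\|DX^\nu_t\|^2_\HH]dt$. Apply \eqref{osc2} to the components of $\th\si-c$, and use $|\EE D_t^\phi X_t^\nu|\le Ca_t$. This gives
\begin{equation}\label{energy}
\tfrac12\EE(X_T^\nu)^2+E_\nu\le\int_0^T\bar\si\cdot\EE D_t^\phi X_t^\nu\,dt+CT^{2H-2\ga}.
\end{equation}
By \eqref{DI}, $\EE D_uX_t^\nu=e^{-\nu(t-u)}\EE\si(X^\nu_u)$ for $u<t$. So, with $s(u)=\bar\si\cdot\EE\si(X_u)$, the integral in \eqref{energy} tends to $\int_0^Ts(u)a_{T-u}\,du$ as $\nu\to0$. On the other hand, \eqref{sde} and duality give
\[
\EE[X_T\,\bar\si\cdot B_T]=\int_0^Ts(u)(a_u+a_{T-u})\,du,
\]
and $\frac12\EE(\bar\si\cdot B_T)^2=|\bar\si|^2\int_0^Ta_u\,du$. Expanding the square and using Fatou's lemma, we obtain
\begin{equation}\label{three}
\tfrac12\EE(X_T-\bar\si\cdot B_T)^2+\int_0^Ta_u\big(s(u)-|\bar\si|^2\big)du+\limsup_{\nu\to0}E_\nu\le CT^{2H-2\ga}.
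\end{equation}
This contains the theorem.
\end{proof}

The next theorem shows that the rate of localization is exact.

\begin{theorem}\label{sharp}
Let $m=1$ and $\si>0$. Suppose that $\si$ has a unique minimum point $x_*$ modulo $1$, and that $\si''(x_*)>0$. Put $d(y)=\mathrm{dist}(y,x_*+\mathbb Z)$. There are $c,C>0$ such that, for $T\ge2$ and $k=1,2$,
\[
cT^{-k\ga}\le\frac1T\int_T^{2T}\EE\,d(X_t)^k\,dt\le CT^{-k\ga}.
\]
\end{theorem}

\begin{proof}
Let $\si_*=\si(x_*)$, so that $\si-\si_*\asymp d^2$. Theorem \ref{nodrift} gives the upper bound for $k=2$. By the Cauchy--Schwarz inequality, it remains to prove the lower bound for $k=1$.

Take $w$, $\th$ and $E_\nu$ from the preceding proof, with $2T$ in place of $T$ and with $\mu=\delta_{x_*}$. We must bound
\[
\Delta=\frac1{wT}\int_T^{2T}\EE\,d(X_t)\,dt
\]
from below. Let $f_0\in C_c^\infty(-\frac12,\frac12)$ equal the identity near $0$. Define a periodic function $f$ by $f(x_*+y)=wf_0(y/w)$ for $|y|\le\frac12$. Then
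\begin{gather*}
|f|\le Cd,\qquad |f'-1|+|f'\si-\si_*|\le C\min(1,d/w),\\
|f''|\le C\th,\qquad |f''(\si-\si_*)|\le Cw^2\th .
\end{gather*}
Let $0<\tau\le1$ and $s\in[T,2T-\tau]$. Put $\zeta=(B_{s+\tau}-B_s)/\tau^H$ and $F=\sin\zeta$. By Lemma \ref{ito},
\begin{multline}\label{incr}
\EE\big[F\big(f(X^\nu_{s+\tau})-f(X^\nu_s)\big)\big]
=\int_s^{s+\tau}\Big\{\EE[f'\si\cos\zeta]\,D_r^\phi\zeta+\EE[Ff''\si D_r^\phi X_r^\nu]\\
-\nu\EE\big[Ff''\|DX^\nu_r\|_\HH^2\big]-\nu\EE\big[f'\langle DF,DX_r^\nu\rangle\big]\Big\}dr,
\end{multline}
where the functions are evaluated at $X^\nu_r$. Put $e_r=\EE\,d(X_r^\nu)/w$. We estimate the four terms in turn.

The number $D_r^\phi\zeta$ lies in $[0,C\tau^{H-1}]$, and its integral over $[s,s+\tau]$ is $\tau^H$. The first term is at least $(\si_*e^{-1/2}-Ce_r)D_r^\phi\zeta$.

For the second term, apply Lemma \ref{osc} to the function $f'-1$. Here $\|F\hat g-D_gF\|_2\le2\tau^{H-1}$, so
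\[
|\EE[Ff''D_r^\phi X^\nu_r]|\le C\tau^{H-1}\sqrt{e_r}+C\tau^{2H-1}/w .
\]
Since $D^\phi_rX^\nu_r\ge0$, replacing $\si$ by $\si_*$ costs at most $Cw^2\EE[\th D_r^\phi X_r^\nu]$. By \eqref{osc2}, this is at most $Cw^2(a_{2T}+w^{1-1/H})\le Cw^{1-1/H}$.

The average over $s$ of the integral of the third term is at most $C\tau E_\nu/T$ in absolute value. By \eqref{three}, $\limsup_\nu E_\nu/T\le Cw^{1-1/H}$. The integral of the fourth term tends to zero with $\nu$, uniformly in $s$, by Lemma \ref{bounds}(ii).

Now average \eqref{incr} over $s$, divide by $\tau^H$, and let $\nu\to0$. With the choice $\tau^H=\ep w$, where $0<\ep\le1$, we obtain
\[
\si_*e^{-1/2}\le C\big(\Delta/\ep+\sqrt\Delta+\ep+\ep^{1/H-1}\big).
\]
Fixing $\ep$ small gives a lower bound for $\Delta$ that does not depend on $T$.
\end{proof}

\begin{example}
For $\si(y)=2-\cos2\pi y$, the effective coefficient is $1$ for every $H>1/2$. The pathwise equation has the effective coefficient $\sqrt3$, and the Brownian equation has $(3\sqrt3/2)^{1/2}$.

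For $\si(y)=(\cos2\pi y,\sin2\pi y)$ we have $\bar\si=0$. Taking $\th=1$ and $w=1$ in the proof of Theorem \ref{nodrift} gives $\EE(X_T-x)^2\le CT$ for $T\ge1$. Thus the growth $T^{2H}$ disappears, although $|\si|\equiv1$.
\end{example}

\section{Equations with drift}

\begin{hypothesis}\label{H}
We have $m=1$. The functions $b,\si\in C^1(\RR)$ have period one, and $\si_*=\min\si>0$. The drift $b$ takes the same value $b_*$ at all minimum points of $\si$.
\end{hypothesis}

The last condition holds automatically if the minimum point is unique modulo $1$. We assume Hypothesis \ref{H} throughout this section, and we put
\begin{gather*}
\beta=\|b\|_\infty,\qquad Z_t=X_t-x-b_*t-\si_*B_t,\\
\ell(y)=\max_z\big\{|b(z)-b_*|-y(\si(z)-\si_*)\big\},\qquad y\ge0 .
\end{gather*}
Then $0\le\ell\le2\beta$, and $\ell(y)\to0$ as $y\to\infty$ by compactness.

\subsection{An exponential estimate}
The constants in this subsection do not depend on $b$. Again we take $x=0$ in the proofs. Let $n\ge2$, $\la>0$ and $T\ge1$ satisfy
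\begin{equation}\label{small}
C_0\,n^4\la\,(1+\beta+\la T^{2H-1})\le1,
\end{equation}
where $C_0=C_0(H,\si)$ is large. Put $\kappa=(1+\|\si'\|_\infty)/n$ and $\al=\si_*+2\kappa$.

Let $\th$ be the periodic tent function of height $n$ and half-width $1/n$, centered at a minimum point of $\si$. Then $\int_0^1\th=1$ and $\th\si\le(\al-\kappa)\th$. Define
\[
\chi(y)=\int_{-\infty}^ye^{\la(z-y)}(\th(z)-1)\,dz .
\]
We have $(e^{\la y}\chi)'=e^{\la y}(\th-1)$. Since $|\int_z^y(\th-1)|\le1$, an integration by parts shows that $|\chi|\le1$. For $0<t\le T$ put
\begin{gather*}
W=e^{-\la\al B_t},\qquad V=e^{\la X_t^\nu}W,\qquad M=\EE V,\\
Q=\EE[VD_t^\phi X_t^\nu],\qquad J=\EE\big[V(\th(X_t^\nu)-1)D_t^\phi X_t^\nu\big].
\end{gather*}
By Lemma \ref{bounds}(iii), $V\in\cD$ and $Q\ge0$. The trivial bound for $J$ is $|J|\le nQ$. The following improvement is the key estimate.

\begin{lemma}\label{key}
If $C_0$ is large enough, then
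\[
\al|J|\le\frac Q{2n}+C\Big(\frac{a_t+\beta/\la}n+n^5\Big)M .
\]
\end{lemma}

\begin{proof}
We write $X$ for $X^\nu$, and we use $D_uX_t\ge0$ throughout. Let $K\ge1$ be a constant to be chosen, and put $R=Kn^2$ and $S=K^2n^3$.

\emph{Step 1: the smooth part of the direction.} Let $g=g_{t,1}$, so that $\hat g$ is a standard Gaussian variable. Let $J_1$ be defined like $J$, with $D_g$ in place of $D^\phi_t$. Integration by parts gives
\[
J_1=\EE\big[WD_g(e^{\la X_t}\chi(X_t))\big]=\EE\big[V\chi(X_t)(\hat g+\la\al D_gB_t)\big].
\]
By \eqref{k1}, $0\le D_gB_t\le a_t$ and $0\le D_gX_t\le D_t^\phi X_t$. Since $|y|\le1+y\tanh y$,
\[
\EE[V|\hat g|]\le M+\EE[D_g(V\tanh\hat g)]\le2M+\la Q+\la\al a_tM .
\]
Hence
\begin{equation}\label{J1}
|J_1|\le2M+\la Q+2\la\al a_tM .
\end{equation}
For the remainder, use \eqref{k1} when $t-u>R$, and split the range $t-u\le R$ dyadically. This gives
\begin{equation}\label{J2}
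|J-J_1|\le\frac{nQ}R+Cn\sum_{\tau=R2^{-j},\ j\ge0}\tau^{2H-2}N_\tau,
\end{equation}
where $N_\tau=\EE\big[V\int_r^tD_uX_t\,du\big]$ and $r=(t-\tau)^+$.

\emph{Step 2: comparison with the past.} Fix $\tau\le R$. Put $Y=P_{\nu(t-r)}X_r$ and $q=e^{\la Y}W$. The variable $Y$ depends only on the noise up to time $r$, and $D_uY\ge0$. Restarting \eqref{mild} at time $r$ gives
\[
\EE[F(X_t-Y)]=\int_r^t\EE\big[F\tilde b_v+\tilde\si_vD^\phi_vF\big]dv,\qquad F\in\cD .
\]
Here $\tilde b_v=P_{\nu(t-v)}b(X_v)$ and $\tilde\si_v=e^{-\nu(t-v)}P_{\nu(t-v)}\si(X_v)$. In particular, $|\tilde b_v|\le\beta$ and $0\le\tilde\si_v\le\|\si\|_\infty$.

We have $D_v^\phi V\le\la VD^\phi_vX_t$ and $D^\phi_vq\ge-\la\al qD_v^\phi B_t$. Taking $F=V$ and $F=q$, and using \eqref{k2}, we get
\begin{equation}\label{two}
\begin{aligned}
\EE[V(X_t-Y)]&\le\tau(\beta M+C\la Q),\\
\EE[q(X_t-Y)]&\ge-\tau(\beta+C\la a_t)\EE q .
\end{aligned}
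\end{equation}
Put $\ep=\la\beta+\la^2a_t$. By convexity, $V\ge q+\la q(X_t-Y)$. So $M\ge(1-C\ep\tau)\EE q$. If $C_0$ is large in terms of $K$, then \eqref{small} gives $C\ep R\le\frac12$ and $S^2\la^2R\le1$. In particular,
\begin{equation}\label{Eq}
\EE q\le(1+C\ep\tau)M .
\end{equation}

\emph{Step 3: the bound for $N_\tau$.} Let $k=1_{[r,t]}$ and $\xi=\hat k+\la\al(t-r)$. Integration by parts gives $\EE[V\xi]=\la N_\tau$. The shift of $\om$ by $\mu\int_0^\cdot k$ leaves $Y$ unchanged and adds $\mu(t-r)$ to $B_t$. So the Cameron--Martin formula gives
\[
\EE[qe^{\mu\xi}]=e^{\mu^2\EE\hat k^2/2}\,\EE q .
\]
Take $\mu=S\la\tau^{H-1/2}$. By \eqref{ind}, $\mu^2\EE\hat k^2\le CS^2\la^2\tau\le C$. Now apply Young's inequality
\[
Vy\le V\log(V/q)-V+qe^y
\]
with $y=\mu\xi$, noting that $\log(V/q)=\la(X_t-Y)$. By \eqref{two} and \eqref{Eq},
\[
\mu\la N_\tau\le C\tau\big(\la^2Q+\ep M+S^2\la^2M\big).
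\]
That is,
\[
\tau^{2H-2}N_\tau\le C\tau^{H-1/2}\Big(\frac{Q+(a_t+\beta/\la)M}S+SM\Big).
\]
Because $H>1/2$, the dyadic sum of $\tau^{H-1/2}$ converges, and it is at most $CR^{1/2}$. Thus \eqref{J2} becomes
\[
|J-J_1|\le\frac Q{Kn}+\frac C{K^{3/2}n}\big(Q+(a_t+\beta/\la)M\big)+CK^{5/2}n^5M,
\]
with $C$ independent of $K$. Choose $K$ large, then $C_0$ large, and add \eqref{J1}.
\end{proof}

\begin{proposition}\label{master}
Assume \eqref{small}. Put $\mathcal V_t=\exp(\la Z_t-2\kappa\la B_t)$ and
\[
\La=\la\int_0^T\ell\big(\tfrac12\la\si_*a_t\big)dt+\frac{\la\beta T+\la^2T^{2H}}n+n^5\la^2T .
\]
Then
\begin{gather}
\sup_{t\le T}\EE\,e^{\la|Z_t|/2}\le Ce^{C\La},\label{m1}\\
\la^2\int_0^Ta_t\,\EE\big[\mathcal V_t(\si(X_t)-\si_*)\big]dt\le C+C\La\sup_{t\le T}\EE\mathcal V_t .\label{m2}
\end{gather}
\end{proposition}

\begin{proof}
Let $\eta(y)=\int_{-\infty}^y\la e^{\la z}(1+\la\chi(z))\,dz$. Then
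\[
\eta''=\la^2e^{\la y}\th\ge0,\qquad |\eta'-\la e^{\la y}|\le\la^2e^{\la y},\qquad|\eta-e^{\la y}|\le\la e^{\la y}.
\]
Put $u(t)=e^{-\la b_*t}\EE[\eta(X_t^\nu)W]$. Lemma \ref{ito}, applied to $(X^\nu,B)$, gives
\begin{align*}
e^{\la b_*t}u'\le{}&\EE[W(\eta'b-\la b_*\eta)]+\EE[W(\eta''\si-\la\al\eta')D_t^\phi X_t^\nu]\\
&-\la\al a_t\EE[W(\eta'\si-\la\al\eta)]+\nu\la\al\,\EE\big[W\eta'\langle DX_t^\nu,1_{[0,t]}\rangle\big].
\end{align*}
We have dropped the nonpositive term $-\nu\EE[W\eta''\|DX_t^\nu\|_\HH^2]$. In order, the four terms on the right are at most
\begin{gather*}
\la\EE[V(b-b_*)]+2\la^2\beta M,\qquad
\la^2\big(\al|J|-\kappa Q+\la\al Q\big),\\
-\la^2\si_*a_t\EE[V(\si-\si_*)]+C\la^2a_tM/n,\qquad C\nu T\la^2Q .
\end{gather*}
The last bound uses \eqref{k2} with $r=0$. Recall that $\kappa\ge1/n$. By Lemma \ref{key}, the total coefficient of $Q$ is negative when $C_0$ is large and $\nu$ is small. Also,
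\[
b-b_*-\tfrac12\la\si_*a_t(\si-\si_*)\le\ell(\tfrac12\la\si_*a_t).
\]
Writing $\mathcal V^\nu_t=e^{-\la b_*t}V$, we conclude that
\begin{multline}\label{gron}
u'+\tfrac12\la^2\si_*a_t\EE\big[\mathcal V^\nu_t(\si(X_t^\nu)-\si_*)\big]\\
\le C\Big(\la\ell(\tfrac12\la\si_*a_t)+\frac{\la\beta+\la^2a_t}n+n^5\la^2\Big)\EE\mathcal V_t^\nu .
\end{multline}
Moreover, $u(0)\le2$ and $\frac12\EE\mathcal V_t^\nu\le u(t)\le2\EE\mathcal V_t^\nu$. By Lemma \ref{bounds}(iii), $\mathcal V_t^\nu\to\mathcal V_t$ in $L^1$ as $\nu\to0$, with bounds uniform in $t\le T$.

Integrating \eqref{gron} now gives \eqref{m2}. Gr\"onwall's lemma gives $\EE\mathcal V_t\le Ce^{C\La}$, and hence
\[
\EE e^{\la Z_t/2}\le(\EE\mathcal V_t)^{1/2}(\EE e^{2\kappa\la B_t})^{1/2}\le Ce^{C\La}.
\]
The pair $(-X,-B)$ solves \eqref{sde} with the coefficients $-b(-\cdot)$ and $\si(-\cdot)$. This gives the same bound for $-Z_t$, and \eqref{m1} follows.
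\end{proof}

\subsection{Velocity and large deviations}

\begin{theorem}\label{ldp}
Assume Hypothesis \ref{H}. For every $\ep>0$,
\[
\lim_{T\to\infty}\frac1{T^{2-2H}}\log\PP\big(|X_T-b_*T-\si_*B_T|>\ep T\big)=-\infty .
\]
Consequently $X_T/T\to b_*$ in probability, and $X_T/T$ satisfies the large deviation principle with speed $T^{2-2H}$ and rate function $(y-b_*)^2/(2\si_*^2)$.
\end{theorem}

\begin{proof}
Fix $K\ge2$, and take $\la=KT^{1-2H}$ and $n=K^2$. Then \eqref{small} holds for large $T$, and
\begin{equation}\label{ratio}
\frac\La{\la T}=\int_0^1\ell\big(\tfrac12H\si_*Ku^{2H-1}\big)du+\frac{\beta+K}{K^2}+K^{11}T^{1-2H}.
\end{equation}
If we let first $T\to\infty$ and then $K\to\infty$, this tends to zero. By \eqref{m1} and Markov's inequality, for every large $K$,
\[
\limsup_{T\to\infty}T^{2H-2}\log\PP(|Z_T|>\ep T)\le-K\ep/4 .
\]
This proves the first assertion. It says that $X_T/T$ is exponentially equivalent to $b_*+\si_*B_T/T$, a Gaussian variable of variance $\si_*^2T^{2H-2}$. Exponentially equivalent families satisfy the same large deviation principle with a good rate function \cite[Theorem 4.2.13]{DZ}.
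\end{proof}

\subsection{Localization}
We use \eqref{m2} in the following way. Suppose that the parameters depend on $T$, and that $\sup_{t\le T}\EE|\mathcal V_t-1|\to0$ as $T\to\infty$. Since $\si$ is bounded,
\begin{equation}\label{crit}
\limsup_{T\to\infty}T^{-2H}\int_0^Ta_t\,\EE[\si(X_t)-\si_*]\,dt\le C\limsup_{T\to\infty}\frac{1+\La}{\la^2T^{2H}}.
\end{equation}
If the left side is zero, then $T^{-1}\int_0^T\EE[\si(X_t)-\si_*]\,dt\to0$. When the minimum point $x_*$ is unique modulo $1$, this means that
\[
\frac1T\int_0^Tf(X_t)\,dt\to f(x_*)\quad\text{in }L^1
\]
for every continuous periodic function $f$.

\begin{theorem}\label{hom}
Assume Hypothesis \ref{H}. Let $\mathsf X^\ep$ be the solution of
\[
d\mathsf X^\ep_t=b(\mathsf X_t^\ep/\ep)\,dt+\si(\mathsf X^\ep_t/\ep)\,dB_t,\qquad \mathsf X_0^\ep=x .
\]
Then for all finite $t_0$ and $p$, as $\ep\to0$,
\[
\sup_{t\le t_0}\|\mathsf X_t^\ep-x-b_*t-\si_*B_t\|_p\to0,\qquad
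\int_0^{t_0}\EE[\si(\mathsf X^\ep_t/\ep)-\si_*]\,dt\to0 .
\]
\end{theorem}

\begin{proof}
Put $T=t_0\ep^{-1/H}$ and $b_0=t_0^{1-H}b$. The process $X_t=\ep^{-1}\mathsf X^\ep_{\ep^{1/H}t}$ is the solution of \eqref{sde} with the noise $\ep^{-1}B_{\ep^{1/H}t}$ and the drift $T^{H-1}b_0$. Indeed, this scaling only multiplies the viscosity in \eqref{mild} by a constant.

Apply Proposition \ref{master} with $\la=KT^{-H}$ and $n=\log T$. Condition \eqref{small} holds for large $T$. If $\ell_0$ is the function $\ell$ associated with $b_0$, then
\[
\lim_{T\to\infty}\La=K\int_0^1\ell_0\big(\tfrac12H\si_*Ku^{2H-1}\big)du ,
\]
and this limit is $o(K)$ as $K\to\infty$. By \eqref{m1},
\[
\limsup_{T\to\infty}\ \sup_{t\le T}\EE\exp\Big(\frac{K|Z_t|}{2T^H}\Big)\le Ce^{o(K)} .
\]
Since $K$ is arbitrary, $Z_t/T^H\to0$ in probability, uniformly in $t\le T$, and each of its exponential moments stays bounded. This proves the first assertion. It also shows that $\sup_{t\le T}\EE|\mathcal V_t-1|\to0$ for every fixed $K$. The right side of \eqref{crit} is $C(1+o(K))/K^2$. Let $K\to\infty$.
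\end{proof}

\begin{theorem}\label{fixed}
Assume Hypothesis \ref{H} and $H>25/26$. Suppose that
\[
\si(y)-\si_*\ge c\,\mathrm{dist}(y,x_*+\mathbb Z)^2
\]
for some minimum point $x_*$ and some $c>0$. Then, as $T\to\infty$,
\[
\frac{X_T-b(x_*)T-\si(x_*)B_T}{T^H}\to0,\qquad \frac1T\int_0^Tf(X_t)\,dt\to f(x_*)
\]
in $L^1$, for every continuous periodic function $f$.
\end{theorem}

\begin{proof}
Here constants may depend on $b$. Since $b$ is Lipschitz, $\ell(y)\le C/y$. Put $\Gamma=T^{2H-1}$. First take $K=\Gamma^{1/12}$, $\la=K/\Gamma$ and $n=K^2$. Then \eqref{small} holds for large $T$, and \eqref{ratio} gives $\La\le C\la T/K=CT/\Gamma$. By \eqref{m1} and Jensen's inequality, for every fixed $k>0$,
\[
\sup_{t\le T}\EE\,e^{k|Z_t|/\Gamma}\le\big(Ce^{CT/\Gamma}\big)^{2k/K}\longrightarrow1 .
\]
The convergence holds because $T=o(\Gamma^{13/12})$ when $H>25/26$. Since $\Gamma\le T^H$, the first assertion follows.

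Next take $\la=k/\Gamma$ and $n=T^{1/26}$. Again \eqref{small} holds for large $T$. We have $\kappa\la T^H\le CkT^{1-H}/n\to0$, and therefore $\sup_{t\le T}\EE|\mathcal V_t-1|\to0$. Moreover, $\la^2T^{2H}\to\infty$, $n^5/\Gamma\to0$ and $\ell\le2\beta$. So the right side of \eqref{crit} is at most $C/k$. Let $k\to\infty$.
\end{proof}

\begin{example}\label{ex}
For $\ep>0$ consider
\[
dX_t=\cos(2\pi X_t)\,dt+\ep\,(2-\cos2\pi X_t)\,dB_t .
\]
When $\ep=0$, every solution converges to an equilibrium. When $\ep>0$, Theorem \ref{ldp} gives $X_t/t\to1$ for every $H>1/2$, however small $\ep$ is. The noise term has mean zero at all times, and yet it changes the velocity from $0$ to $1$.

If the drift is replaced by $\sin2\pi X_t$, then $x_*=0$ is a repelling equilibrium. For $H>25/26$, Theorem \ref{fixed} shows that the solution nevertheless spends asymptotically all of its time near $\mathbb Z$.
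\end{example}

\end{document}
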